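\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]

\begin{document}
\title[The Sharp Threshold for 3D MHD Around Couette Flow]{The Sharp Sobolev Threshold for 3D MHD Around Couette Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Sobolev stability threshold of Couette flow for the three-dimensional incompressible MHD equations in a nonzero constant magnetic field of direction $(\sigma,0,1)$, $\sigma\in\Q$. Let $\mu$ be the common value of viscosity and resistivity. Every divergence-free perturbation of size at most $\delta\mu^{5/6}$ in $H^4$ is globally stable, with inviscid damping and enhanced dissipation. This exponent was previously known only for $\sigma=0$ and data with vanishing streamwise average. For general data the best exponent was $1$.

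Conversely, for every $0<\gamma<5/6$ and every $N$ there are perturbations of size at most $\eps=\mu^\gamma$ in $H^N$ whose velocity grows to $\eps^{2/5+}$ in $L^2$. The growth comes from an arbitrarily long chain of echoes, which we follow in the full nonlinear equations. Hence the threshold is exactly $5/6$ in every $H^N$ with $N\ge4$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This article determines how large a perturbation of the stationary state
\[
V_s=(y,0,0),\qquad B_s=\alpha n,\qquad n=\frac{(\sigma,0,1)}{\sqrt{1+\sigma^2}},\qquad \alpha\neq0,\quad\sigma\in\Q,
\]
of the incompressible magnetohydrodynamic (MHD) equations can be before stability is lost. On $\T\times\R\times\T$ the perturbations of the velocity and of the magnetic field solve
\begin{equation}\label{MHD}
\begin{aligned}
\p_tV+y\p_xV+V^ye_1+V\cdot\nabla V+\nabla\Pi&=\mu\Delta V+\alpha\p_nB+B\cdot\nabla B,\\
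\p_tB+y\p_xB-B^ye_1+V\cdot\nabla B&=\mu\Delta B+\alpha\p_nV+B\cdot\nabla V,\\
\nabla\cdot V=\nabla\cdot B&=0,
\end{aligned}
\end{equation}
where $\p_n=n\cdot\nabla$ and $0<\mu\le1$.

For $\sigma=0$, Knobel \cite{Kno} proved stability for data of size $\mu^{5/6}$ whose average in $x$ vanishes. He also showed that for smaller exponents his energy functional, which has the same regularity as the data, cannot stay bounded. Without the assumption on the average, the best known exponent is $1$, for strong fields \cite{WXZ}.

This leaves two questions. The $x$-average is not mixed by the flow, so it might raise the threshold. On the other hand, the threshold might drop below $5/6$ when the data are much smoother than the norm in which the solution is measured. We show that neither happens, for any rational $\sigma$. For data of size $\eps$ there are two regimes.

\medskip
\noindent$\diamond$ \emph{Stability.} If $\eps\le\delta\mu^{5/6}$, the velocity remains of size $\eps$ and the $x$-dependent modes decay on the time scale $\mu^{-1/3}$.

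\medskip
\noindent$\diamond$ \emph{Echo cascade.} If $\eps=\mu^\gamma$ with $0<\gamma<5/6$, the velocity can be amplified by almost $\eps^{-3/5}$, whichever Sobolev norm is used for the data.

\subsection{Main results}
Let $K_=$ be the $x$-average of a function $K$, and let $K_{\neq}=K-K_=$. Since $\sigma$ is rational, the lines of $B_s$ are closed. We write $\bar K$ for the average along them and $\tilde K=K-\bar K$. We complete $e_2,n$ to an orthonormal basis with $m=(1,0,-\sigma)/\sqrt{1+\sigma^2}$, write $V^m=V\cdot m$ and $V^n=V\cdot n$, and define the averaged vorticity
\[
F=\p_m\bar V^y-\p_y\bar V^m .
\]
For $\sigma=0$ the bar is the $z$-average, $m=e_1$ and $n=e_3$.

\begin{thm}[Stability for general data]\label{thm:stab}
Let $\alpha\ne0$ and $\sigma\in\Q$. There are $c_0,\delta>0$ such that for all $0<\mu\le1$ and all divergence-free data with
\[
\|(V_{in},B_{in})\|_{H^4}=\eps\le\delta\mu^{\frac56},
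\]
the solution of \eqref{MHD} is global and satisfies the following for all $t\geq0$.

\medskip
\noindent$\bullet$ The velocity and the $x$-average are not amplified:
\[
\|V(t)\|_{L^2}+\|B_=(t)\|_{L^2}\lesssim\eps .
\]
\noindent$\bullet$ The oscillating modes are damped:
\[
\|(\tilde V,\tilde B)_{\neq}(t)\|_{L^2}+\la t\ra\|(\tilde V^y,\tilde B^y)_{\neq}(t)\|_{L^2}\lesssim\eps e^{-c_0\mu^{1/3}t}.
\]
\noindent$\bullet$ The averaged vorticity grows at most by a quadratic correction:
\[
\|F_{\neq}(t)\|_{L^2}+\la t\ra\|\bar V^m_{\neq}(t)\|_{L^2}+\la t\ra^2\|\bar V^y(t)\|_{L^2}\lesssim(\eps+\mu^{-1}\eps^2)e^{-c_0\mu^{1/3}t}.
\]
\noindent$\bullet$ The other averaged components obey the linear rates:
\[
\la t\ra^{-1}\|\bar B^x_{\neq}(t)\|_{L^2}+\|(\bar B^y,\bar B^z,\bar V^n)_{\neq}(t)\|_{L^2}\lesssim\eps e^{-c_0\mu^{1/3}t}.
\]
\end{thm}

The term $\mu^{-1}\eps^2$ is the nonlinear transient growth found in \cite{Kno}. The second result describes what happens for larger data.

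\begin{thm}[Instability in every Sobolev space]\label{thm:inst}
Let $\alpha\in\R$, $\sigma\in\Q$, $N\ge0$ and $\kappa>0$. If $\eps>0$ is small enough and $0<\mu\le\eps^{\frac65+\kappa}$, there are smooth divergence-free data with vanishing $x$-average and $\|(V_{in},B_{in})\|_{H^N}\le\eps$ whose solution is smooth and satisfies
\[
\|\bar V^y(t_*)\|_{L^2}\ge\eps^{\frac25+\kappa}\qquad\text{at some time }t_*\le\eps^{-\frac25-\kappa}.
\]
\end{thm}

\begin{cor}[The threshold]\label{cor}
Let $\alpha\ne0$, $\sigma\in\Q$, $N\ge4$ and $\gamma\ge0$. The following holds if and only if $\gamma\ge5/6$: there are $\delta,C>0$ such that, for all $0<\mu\le1$, all divergence-free data of $H^N$ norm $\eps\le\delta\mu^\gamma$ have a global solution with $\sup_t\|V(t)\|_{L^2}\le C\eps$.
\end{cor}

Sufficiency is Theorem~\ref{thm:stab}. For necessity, apply Theorem~\ref{thm:inst} with $\eps=\mu^{\gamma'}$, $\gamma<\gamma'<5/6$, and $\kappa$ small. The solutions in Theorem~\ref{thm:inst} are two-dimensional, so the corollary also holds for the $2d$ MHD equations around Couette flow without a background field.

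\begin{rem}
Theorem~\ref{thm:inst} gives a transient amplification by a power of $\eps$. We do not claim that the perturbation reaches size one. We also do not treat irrational $\sigma$, or sizes between $\delta\mu^{5/6}$ and $\mu^{5/6-o(1)}$.
\end{rem}

\subsection{Change of Coordinates}
Let $W^\pm=V\pm B$ be the Els\"asser variables and $W=(W^+,W^-)$. We pass to the moving frame by $w^\pm(t,x,y,z)=W^\pm(t,x+yt,y,z)$, and define $v,b,f$ in the same way. Set
\begin{gather*}
\p_y^t=\p_y-t\p_x,\qquad\nabla_t=(\p_x,\p_y^t,\p_z),\qquad\Delta_t=\nabla_t\cdot\nabla_t,\qquad\Lambda_t=(-\Delta_t)^{\frac12},\\
D=\p_t-\mu\Delta_t,\qquad D^\pm=D\mp\alpha\p_n .
\end{gather*}
With the Leray projection $\mathbb P$ associated with $\nabla_t$, the equations become
\begin{equation}\label{els}
\begin{gathered}
D^\pm w^\pm=\mathcal L^\pm w-\mathbb PQ^\pm,\qquad\nabla_t\cdot w^\pm=0,\\
\mathcal L^\pm w=-w^{\mp,y}e_1+\nabla_t\Delta_t^{-1}\p_x(w^{+,y}+w^{-,y}),\qquad Q^\pm=w^\mp\cdot\nabla_tw^\pm .
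\end{gathered}
\end{equation}

\subsection{Literature Overview}
For the $3d$ Navier--Stokes equations, Sobolev stability of Couette flow was proved with exponent $3/2$ in \cite{BGM} and with exponent $1$ in \cite{WZ}. In two dimensions the exponent $1/3$ was reached in \cite{MZ}, and at low regularity the exponent $1/2$ is optimal \cite{LMZ}.

For $3d$ MHD with a strong field, Liss \cite{Liss} obtained the exponent $1$ for Diophantine $\sigma$ by integrating the Alfv\'en oscillations by parts in time. Unequal diffusivities are treated in \cite{RZZ}. Wang, Xu and Zhang \cite{WXZ} obtained the exponent $1$ for rational $\sigma$ and large $|\alpha|$, using the splitting into the modes $\bar K$ and $\tilde K$. For $2d$ MHD with a streamwise field, see \cite{Dol,Kno24,Kno25} and the recent exponent $1/3$ of Wu, Yu and Zhu \cite{WYZ}.

The closest work is \cite{Kno}. The exponent $5/6$, the weight $\mu^{1/6}$ on the averaged vorticity, and the heuristic chain between vorticity and magnetic potential all come from there, and single links of this chain are established there. The corrected velocity in Lemma~\ref{lem:lin} is also due to Knobel \cite{Kno24,Kno}.

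Our normal forms rest on the classical fact that three Alfv\'en waves resonate only if one of them is constant along the field \cite{SMM}. The same phase is used for a cubic energy correction in \cite{WYZ}. Nonlinear echo chains were constructed by Bedrossian \cite{Bed} for the Vlasov equation and by Deng and Masmoudi \cite{DM} for the Euler equations. See also \cite{KZ} for echoes in resistive MHD and \cite{ZZ} for a sharp threshold in a kinetic model. We use the space-time norms of Chemin and Lerner \cite{CL}, and a radius of analyticity that depends on the solution as in \cite{CGP}.

\subsection{Notations and Conventions}
The frequency is $\xi=(k,\eta,l)$, and $\xi_t=(k,\eta-kt,l)$. The bar is the projection onto $\sigma k+l=0$. Thus $\p_n^{-1}$ is bounded on functions with $\bar K=0$. On averaged functions $\p_n=0$, $\p_x=m^x\p_m$ and $\p_z=-\sigma\p_x$. We set
\[
T=\mu^{-\frac13},\qquad T_k=T|k|^{-\frac23},\qquad\text{so that}\qquad\mu^{\frac56}=T^{-\frac52}.
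\]
Fix an integer $s\ge3$, and let $c\in(0,1]$ be the constant chosen in Lemma~\ref{lem:lin}. On an interval $I=[t_0,t_1]$ we define
\begin{align*}
\|a\|_p&=\Big\|\la\xi\ra^s\big\|e^{c\one_{k\ne0}(t-t_0)/T}\hat a(t,\xi)\big\|_{L^p(I)}\Big\|_{L^2_\xi},\qquad\|a\|_X=\|a\|_\infty+T^{-\frac32}\|\nabla_ta\|_2,\\
\|N\|_Y&=\inf\big\{\|N_1\|_1+T^{\frac32}\|\Lambda_t^{-1}N_2\|_2+\|T_k^{\frac12}N_3\|_2:\ N=N_1+N_2+N_3,\ (N_3)_==0\big\}.
\end{align*}
When $s$ is replaced by $0$ we write $\|\cdot\|_{p,0}$ and $\|\cdot\|_{X,0}$. For $\frac1r=\frac1p+\frac1q$, the inequalities of Minkowski and Young give
\[
\|aa'\|_r\lesssim\|a\|_p\|a'\|_q,\qquad\|aa'\|_{r,0}\lesssim\|a\|_p\|a'\|_{q,0},\qquad\|aa'\|_X\lesssim\|a\|_X\|a'\|_X .
\]
We use these bounds, and $\|a_{\neq}\|_p\le\|\p_xa\|_p$, without comment. Up to Section~\ref{sec:late}, implicit constants depend only on $\alpha,\sigma,s$.

\section{Effects and Heuristics}

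\subsection{The Field-Line Average}
The constant field drops out when \eqref{els} is averaged. Put
\[
P=\tfrac12(Q^++Q^-)=v\cdot\nabla_tv-b\cdot\nabla_tb,\qquad E=\overline{v^yb^m-v^mb^y}.
\]
Using $\p_m\bar w^{\pm,m}+\p_y^t\bar w^{\pm,y}=0$, we obtain
\begin{align}
Df&=\p_y^t\bar P^m-\p_m\bar P^y,\label{eq:f}\\
D\bar b&=\bar b^ye_1+\tfrac12(\bar Q^--\bar Q^+),\qquad\text{in particular}\quad D\bar b^y=\p_mE,\label{eq:b}\\
D\bar w^{\pm,n}&=-n^x\bar w^{\mp,y}-\bar Q^{\pm,n},\label{eq:h}\\
D\bar w^\pm_=&=-\mathbb P\bar Q^\pm_=,\qquad\bar w^{\pm,y}_==0.\label{eq:00}
\end{align}

\subsection{Heuristics on the Threshold}
This subsection is not used in the proofs. By \eqref{eq:b}, $\bar b^x$ grows like $\eps t$ until time $T$. Consider a vorticity mode $(k,\eta)$ with bounded $k$ and large $\eta$. At its critical time $t=\eta/k$ it deforms this magnetic field. The Lorentz force then feeds the vorticity mode $(k-2,\eta)$, whose critical time comes later. As computed in \cite{Kno}, one such echo gains a factor $\eps^2t^5$. If $\eps^2T^5$ is a negative power of $\mu$, finitely many echoes compensate any Sobolev weight.

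A nonzero $x$-average causes two difficulties for stability. First, the term $w_=^{\mp,y}\p_y^t\bar b^x$ has size $\eps^2t^2$. Its time integral $\mu^{-1}\eps^2$ suggests the exponent $1$. However, this term forces $w^\pm$ with the phase of the opposite wave, and we remove it by a normal form.

Second, the $x$-average lives for a time $\mu^{-1}\gg\eps^{-1}$. The shear $\bar w_=^{\mp,z}(y)\p_z$ can create small scales in $y$ during this time, so we do not expect a uniform $H^s$ bound. This shear is the only resonant interaction, and it commutes with $\p_z$. We therefore propagate regularity in $\p_z$ and $T^{-1}\p_y$. This is enough to keep the $x$-dependent modes decaying.

\subsection{Linear Estimates}
Both lemmas are proved at each fixed frequency, so they also hold with $s$ replaced by $0$.

\begin{lemma}\label{lem:time}
For $p\in\{1,2\}$ we have $\|T_k^{-1/p}a_{\neq}\|_p\lesssim\|a\|_X$. Moreover,
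\[
\|\p_x\Lambda_t^{-1}a\|_2+\|\p_x^2\Lambda_t^{-2}a\|_1\lesssim\|a\|_\infty,\qquad\|\p_x\Lambda_t^{-1}a\|_1\lesssim\|a\|_2,\qquad\|\p_xa\|_1\lesssim\|\nabla_ta\|_2 .
\]
\end{lemma}
\begin{proof}
On $|t-\eta/k|\le T_k$ we use the supremum. On the complement, $k^2T_k^3=T^3$ gives $|\xi_t|^{-1}\le T_k^{1/2}T^{-3/2}$ and $\||\xi_t|^{-1}\|_{L^2_t}\lesssim T_kT^{-3/2}$. H\"older's inequality gives the first claim. The others follow from $\int_\R k^2|\xi_t|^{-2}\dd t\le\pi$.
\end{proof}

\begin{lemma}\label{lem:lin}
If $c=c(\alpha,\sigma)$ is small enough, the following hold.

\smallskip
\noindent{\rm(a)} $\|a\|_X\lesssim\|a(t_0)\|_{H^s}+\|Da\|_Y$.

\smallskip
\noindent{\rm(b)} Suppose that $\bar w^\pm=0$, $\bar r^\pm=0$, $\nabla_t\cdot w^\pm=0$ and $D^\pm(w^\pm-r^\pm e_1)=\mathcal L^\pm w+N^\pm$. Then
\[
\|w\|_X\lesssim\|w(t_0)\|_{H^s}+\|r\|_X+\|N\|_Y .
\]
\end{lemma}
\begin{proof}
We prove (b) and omit hats. Write $w^\pm=v\pm b$ and set
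\[
\omega^\pm=w^\pm-r^\pm e_1+(\alpha\p_n)^{-1}b^ye_1 .
\]
The $y$-components give $Db^y=\alpha\p_nv^y+O(|N|)$, so $D^\pm(\alpha\p_n)^{-1}b^y=w^{\mp,y}+O(|N|)$. Hence
\[
D^\pm\omega^\pm=\frac{k\xi_t}{|\xi_t|^2}(\omega^{+,y}+\omega^{-,y})+O(|N|).
\]
Since $\omega^{\pm,y}=w^{\pm,y}$, we have $|w|\lesssim|\omega|+|r|$ and $|\xi_t\cdot\omega^\pm|\lesssim|k|(|\omega|+|r|)$. Therefore
\[
\tfrac12\p_t|\omega|^2+\mu|\xi_t|^2|\omega|^2\le C\frac{k^2}{|\xi_t|^2}|\omega|(|\omega|+|r|)+C|N||\omega| .
\]
We insert the exponential weight and apply Gr\"onwall's inequality with $\int k^2|\xi_t|^{-2}\dd t\le\pi$. The weight produces the term $cT^{-1}\one_{k\ne0}|\omega|^2$, which Lemma~\ref{lem:time} absorbs for small $c$. The three parts of $N$ are paired with $\omega\in L^\infty_t$, $|\xi_t|\omega\in L^2_t$ and $\omega\in L^2_t$, respectively. This proves (b). Part (a) is the same argument without the term containing $k^2|\xi_t|^{-2}$.
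\end{proof}

\section{Main Theorems and Energies}
We first remove the linear growth of the magnetic field. Define
\[
b_H=e^{\mu\int_0^t\Delta_\tau\dd\tau}\,\bar b_{in,\neq},\qquad b_L=b_H+t\,b_H^ye_1,\qquad\beta=t\,\p_y^tb_H^y .
\]
Then $Db_L=b_L^ye_1$, $\nabla_t\cdot b_L=0$, and
\begin{equation}\label{eq:bL}
b_L\cdot\nabla_t=b_H\cdot\nabla,\qquad\p_y^tb_L=\p_y^tb_H+\beta e_1 .
\end{equation}
The \textbf{adapted unknowns} are given by
\begin{equation}\label{dec}
w^\pm=d^\pm\pm b_L,\qquad d^\pm=u^\pm+v_*\pm b_*+h^\pm n .
\end{equation}
Here $u^\pm=\tilde w^\pm+\bar w^\pm_=$, the fields $v_*$ and $b_*$ are the parts of $\bar v_{\neq}$ and $\bar b_{\neq}-b_L$ orthogonal to $n$, and $h^\pm=n\cdot(\bar w^\pm_{\neq}\mp b_L)$. Each summand is divergence-free, and $v_*^y=\bar v^y$. For the $x$-average at late times we use the multiplier
\[
A(\eta,l)=\max\big(\la l\ra,|\eta|/T\big)^s .
\]
The precise form of Theorem~\ref{thm:stab} is the following. As in \cite{Kno}, it allows an initial vorticity of size $\mu^{2/3}$.

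\begin{thm}\label{thm:main}
There is $\delta>0$ such that the solution is global whenever
\[
\|(u,h)_{in}\|_{H^s}+\|\bar b_{in,\neq}\|_{H^{s+1}}+T^{-\frac12}\|f_{in}\|_{H^s}\le\eps\le\delta T^{-\frac52}.
\]
\noindent$\bullet$ On the interval $[0,T^2]$,
\begin{gather*}
\|u\|_X+\|b_*\|_X+T\|b_*^y\|_X\lesssim\eps,\\
\|f\|_X\lesssim\|f_{in}\|_{H^s}+T^3\eps^2,\qquad\|h\|_X\lesssim\eps+|\sigma|\|f\|_X .
\end{gather*}
\noindent$\bullet$ For $t\ge T^2$,
\[
\|AW_=(t)\|_{L^2}\lesssim\eps,\qquad\|W_{\neq}(t)\|_{H^s}\lesssim\eps e^{-\frac{ct}{2T}} .
\]
\end{thm}

On $[0,t_1]$ with $t_1\le T^2$ we use the \textbf{energy}
\[
\E=\eps+\|u\|_X+\|b_*\|_X+T\|b_*^y\|_X+T^{-\frac12}\|(f,h)\|_X .
\]

\begin{prop}\label{prop:u}
If $T^{5/2}\E\le1$, then $\|u\|_X\lesssim\eps+T^{5/2}\E^2$.
\end{prop}

\begin{prop}\label{prop:av}
If $T^{5/2}\E\le1$, then
\begin{gather}
\|f\|_X\lesssim\|f_{in}\|_{H^s}+T^3\E^2,\qquad\|b_*\|_X+T\|b_*^y\|_X\lesssim T^{\frac52}\E^2,\label{est:fb}\\
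\|h\|_X\lesssim\eps+|\sigma|\|\bar v^y\|_1+T^{\frac52}\E(\E+\|h\|_X).\label{est:h}
\end{gather}
Estimate \eqref{est:h} also holds with the norms $\|h\|_{X,0}$ and $\|\bar v^y\|_{1,0}$.
\end{prop}

The next two propositions hold on intervals $I=[t_0,t_1]$ of any length, for a small constant $\delta_0>0$. Put
\[
\mathcal Q^\pm=W^\mp_{\neq}\cdot\nabla W^\pm_{\neq},\qquad
\mathcal M=\|e^{c(t-t_0)/T}W_{\neq}\|_{L^\infty(I;H^s)}+\|e^{c(t-t_0)/T}\nabla W_{\neq}\|_{L^2(I;H^s)} .
\]

\begin{prop}\label{prop:zero}
If $\eps_0:=\|W_=(t_0)\|_{H^s}+\|\mathcal Q_=\|_{L^1(I;H^s)}\le\delta_0T^{-5/2}$, then $\sup_I\|AW_=\|_{L^2}\lesssim\eps_0$.
\end{prop}

\begin{prop}\label{prop:late}
If $\sup_I\|AW_=\|_{L^2}\le\delta_0T^{-5/2}$ and $\mathcal M\le1$, then for some $j=j(s)$
\[
\mathcal M\lesssim T^j\big(\|W_{\neq}(t_0)\|_{H^s}+\mathcal M^2\big).
\]
\end{prop}

The propositions are proved in Sections~\ref{sec:u}--\ref{sec:late}. The first two use the following bounds.

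\begin{lemma}\label{lem:basic}
On $[0,t_1]\subset[0,T^2]$ we have $\|\beta\|_X\lesssim T^2\eps$ and, for $p\in\{1,2,\infty\}$,
\begin{gather}
T^2\|\nabla b_H\|_p+T\big(\|\nabla b_L\|_p+\|\nabla_tb_H\|_p+\|D\beta\|_p\big)+\|\beta\|_p\lesssim T^{2+\frac1p}\eps,\label{b1}\\
\|d\|_\infty+\|v_*\|_\infty+\|\p_xv_*\|_2+\|\p_x\bar v^y\|_1+\|\p_xb_*\|_2\lesssim T^{\frac12}\E,\qquad\|\nabla_tv_*\|_2\lesssim T\E .\label{b2}
\end{gather}
For every function $a$,
\begin{equation}\label{b3}
\|w^\pm\cdot\nabla_ta\|_1\lesssim T\E\|\nabla_ta\|_2,\qquad\|w^\pm\cdot\nabla_ta\|_{1,0}\lesssim T\E\|\nabla_ta\|_{2,0}.
\end{equation}
\end{lemma}
\begin{proof}
For $k\ne0$ we have $\mu\int_0^t|\xi_\tau|^2\dd\tau\ge t^3/(12T^3)$. Half of this exponent absorbs the time weights, and the other half gives the dissipation integral. Thus $\|\la t\ra^i\nabla b_H\|_X\lesssim T^i\eps$ for $i=0,1,2$. Together with $|\xi_t|\lesssim\la t\ra|\xi|$, the identity $D\beta=(\p_y^t-t\p_x)b_H^y$ and Lemma~\ref{lem:time}, this gives the bounds on $b_H$, $b_L$ and $\beta$.

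Incompressibility gives $|\hat v_*|\le|\hat f|/|\xi_t|$, $|\hat v_*^y|\lesssim|k||\hat f|/|\xi_t|^2$ and $|k\hat b_*|\lesssim|\xi_t||\hat b_*^y|$. So \eqref{b2} follows from Lemma~\ref{lem:time}.

Finally, $\|u\|_2\le T\|u\|_\infty$ because $t_1\le T^2$. With Lemma~\ref{lem:time} we get $\|d\|_2\lesssim T\E$. Now \eqref{b3} follows from
\[
w^\pm\cdot\nabla_t=(d^\pm\pm b_H)\cdot\nabla_t\pm tb_H^y\p_x,\qquad\|tb_H\|_\infty\lesssim T\eps,\qquad\|\p_xa\|_1\lesssim\|\nabla_ta\|_2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the standard local theory there is a solution in $C_tH^s\cap L^2_tH^{s+1}$, which continues as long as its $H^s$ norm is bounded. Since $Q^\pm\in L^2_tH^s$ locally, Lemma~\ref{lem:lin} shows that $\E$ is finite. It is continuous in $t_1$ by dominated convergence.

Propositions~\ref{prop:u} and~\ref{prop:av}, together with $\|\bar v^y\|_1\lesssim\|f\|_X$, give $\E\lesssim\eps+T^{5/2}\E^2$ as long as $T^{5/2}\E\le1$. Hence $\E\lesssim\eps$ on $[0,T^2]$ for small $\delta$. The first assertion now follows from \eqref{est:fb} and \eqref{est:h}.

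At $t_0=T^2$ we therefore have $\|W_=\|_{H^s}\lesssim\eps$ and $\|W_{\neq}\|_{H^s}\lesssim T^{2s+1}\eps e^{-cT}$. Suppose that $\mathcal M\le C_1\eps e^{-cT/2}$ on $[T^2,t_1]$. For small $\delta$ we have $\|\mathcal Q_=\|_{L^1H^s}\lesssim\mathcal M^2\le\eps$, so Proposition~\ref{prop:zero} gives $\|AW_=\|_{L^2}\lesssim\eps$. Proposition~\ref{prop:late} then yields
\[
\mathcal M\le CT^{j+2s+1}\eps e^{-cT}+CC_1\delta T^je^{-cT/2}\mathcal M .
\]
Every power of $T$ is bounded by a multiple of $e^{cT/2}$. So we can choose $C_1$ large and then $\delta$ small to obtain $\mathcal M\le\frac12C_1\eps e^{-cT/2}$. The bound thus holds for all $t_1$, and it implies the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Apply Theorem~\ref{thm:main} with $s=3$ and take $c_0=c/4$. For $t\ge T^2$ we have $t/T\ge\sqrt t$, so the exponential absorbs all powers of $t$ and the claims follow.

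Let $t\le T^2$. For $k\ne0$ we have $\la t\ra\lesssim\la\xi\ra|\xi_t|$, and incompressibility gives $|\xi_t||\hat u^y|\le|(k,l)||\hat u|$. This proves the second and third claims, and also
\[
\|v_*(t)\|_{L^2}\lesssim\la t\ra^{-1}T^{\frac12}\eps .
\]
For $t\le T^{1/2}$ we have $\|w(t)\|_{H^3}\lesssim T^{1/2}\eps$, and so $\|Df\|_{L^2}\lesssim\la t\ra^2T\eps^2$. On $[0,T^{1/2}]$, Lemma~\ref{lem:lin} then gives $\|f\|_{\infty,0}\lesssim\eps+T^{5/2}\eps^2\lesssim\eps$. Thus $\|v_*(t)\|_{L^2}\lesssim\eps$ for all $t\le T^2$.

Moreover, $\int_{T^{1/2}}^\infty|k||\xi_t|^{-2}\dd t\lesssim\la\eta\ra T^{-1/2}$. Splitting the time integral at $T^{1/2}$ gives $\|\bar v^y\|_{1,0}\lesssim\eps$ on $[0,T^2]$. Proposition~\ref{prop:av} then gives $\|h\|_{X,0}\lesssim\eps$. The first and fourth claims follow from \eqref{dec}.
\end{proof}

\section{Non-Average Energy Estimates}\label{sec:u}
In this section we prove Proposition~\ref{prop:u}. We first isolate the two large parts of the nonlinearity.

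\begin{lemma}\label{lem:Q}
Let $J^\pm=w^\mp\cdot\nabla_th^\pm$. Then
\[
Q^\pm=\pm\beta\tilde w^{\mp,y}e_1+J^\pm n+R^\pm,
\]
where
\[
\|R\|_1+\|\tilde J\|_Y+\|\bar J_=\|_Y\lesssim T^{\frac52}\E^2,\qquad\|Q\|_1\lesssim T^3\E^2 .
\]
\end{lemma}
\begin{proof}
Insert \eqref{dec} in the second factor of $Q^\pm$. By \eqref{b2} and \eqref{b3},
\[
\|w^\mp\cdot\nabla_t(u^\pm+v_*\pm b_*)\|_1\lesssim T^{\frac52}\E^2 .
\]
By \eqref{eq:bL},
\begin{align*}
w^\mp\cdot\nabla_tb_L={}&\mp b_H\cdot\nabla b_L+(d^{\mp,x}\p_x+d^{\mp,z}\p_z)b_L+d^{\mp,y}\p_y^tb_H\\
&+(\bar v^y\mp b_*^y)\beta e_1+\tilde w^{\mp,y}\beta e_1 .
\end{align*}
In the norm $\|\cdot\|_1$, the first line is bounded by $T^{1/2}\E\cdot T^2\eps$. The next term is bounded by
\[
\|\bar v^y\|_1\|\beta\|_\infty+\|b_*^y\|_\infty\|\beta\|_1\lesssim T^{\frac52}\E^2 .
\]
This proves the bound on $R$. The bound on $Q$ follows from $\|\beta\|_1\lesssim T^3\eps$, \eqref{b3} and $\|\nabla_th\|_2\le T^2\E$.

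Since $h$ is averaged and has no $x$-average,
\[
\tilde J^\pm=(\tilde w^\mp_{\neq}+\tilde w^\mp_=)\cdot\nabla_th^\pm,\qquad\bar J^\pm_==\p_y(\bar w^{\mp,y}h^\pm)_= .
\]
We treat these three terms as $N_1$, $N_3$ and $N_2$ in the definition of $Y$. As $\|\bar w^y\|_2\lesssim T^{1/2}\E$, this gives
\[
\|\tilde J\|_Y+\|\bar J_=\|_Y\lesssim\big(\|u_{\neq}\|_2+T^{\frac12}\|u\|_\infty\big)\|\nabla_th\|_2+T^{\frac32}\|\bar w^y\|_2\|h\|_\infty\lesssim T^{\frac52}\E^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:u}]
The term $\beta\tilde w^{\mp,y}$ has vanishing field-line average. So \eqref{eq:00} and Lemmas~\ref{lem:lin}(a) and~\ref{lem:Q} give the required bound for $\bar w_=$.

For $\tilde w$ we use the normal form
\[
q^\mp=(2\alpha\p_n)^{-1}\tilde w^{\mp,y},\qquad r^\pm=\beta q^\mp,\qquad\|r\|_X\lesssim T^2\E^2 .
\]
Since $D^\pm=D^\mp\mp2\alpha\p_n$ and $\p_n\beta=0$, we have $D^\pm r^\pm=\mp\beta\tilde w^{\mp,y}+D^\mp r^\pm$. Therefore $D^\pm(\tilde w^\pm-r^\pm e_1)=\mathcal L^\pm\tilde w+N^\pm$ with
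\[
N^\pm=\pm\nabla_t\Delta_t^{-1}\p_x(\beta\tilde w^{\mp,y})-\mathbb P(\tilde J^\pm n+\tilde R^\pm)-e_1D^\mp r^\pm .
\]
By Lemma~\ref{lem:time}, the first term is bounded in $\|\cdot\|_1$ by $\|\beta\|_2\|u\|_\infty\lesssim T^{5/2}\E^2$. The second is covered by Lemma~\ref{lem:Q}. For the third we write
\[
D^\mp r^\pm=q^\mp D\beta+\beta D^\mp q^\mp-2\mu\nabla_t\beta\cdot\nabla_tq^\mp .
\]
The $y$-component of \eqref{els} gives $|\widehat{D^\mp q^\mp}|\lesssim|k||\xi_t|^{-1}|\hat u|+|\hat Q|$. Hence
\begin{align*}
\|D^\mp r^\pm\|_1&\lesssim\big(\|D\beta\|_1+\|\beta\|_2\big)\|u\|_\infty+\|\beta\|_\infty\|Q\|_1+\|\beta\|_X\|u\|_X\\
&\lesssim T^{\frac52}\E^2+T^5\E^3\lesssim T^{\frac52}\E^2 .
\end{align*}
Lemma~\ref{lem:lin}(b) concludes the proof.
\end{proof}

\section{The Field-Line Average Energy Estimates}
In this section we prove Proposition~\ref{prop:av}. Each step uses Lemma~\ref{lem:lin}(a) and the bounds \eqref{b1}--\eqref{b2}.

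\medskip
\noindent\textbf{Bound on $f$.} By \eqref{eq:f} it suffices to show $\|(\bar P^m,\bar P^y)\|_2\lesssim T^{3/2}\E^2$. We split
\[
\bar P=\overline{\tilde v\cdot\nabla_t\tilde v-\tilde b\cdot\nabla_t\tilde b}+\bar v\cdot\nabla_t\bar v-\bar b\cdot\nabla_t\bar b .
\]
The first term is bounded by $\|u\|_\infty\|\nabla_tu\|_2\lesssim T^{3/2}\E^2$. Components along $n$ do not enter the $(m,y)$-components of the other two. For the velocity, $\bar v\cdot\nabla_t=\bar v^m\p_m+\bar v^y\p_y^t$ gives the bound
\[
\|\bar v^m\|_\infty\|\p_xv_*\|_2+\|\bar v^y\|_2\|f\|_\infty\lesssim T\E^2 .
\]
For the magnetic field let $b_1=b_*+\bar b_=$. Then $\|b_1\|_X\lesssim\E$, and $\bar b-b_1-b_L$ is parallel to $n$. We have
\[
\|\bar b\cdot\nabla_tb_1\|_2\lesssim\|\bar b^m\|_\infty\|\p_xb_*\|_2+\|\bar b^y\|_\infty\|\nabla_tb_1\|_2\lesssim T\E\cdot T^{\frac12}\E+\E\cdot T^{\frac32}\E .
\]
Finally, $\bar b\cdot\nabla_tb_L=(b_H\cdot\nabla+b_1^m\p_m)b_L+b_*^y\p_y^tb_L$, so
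\[
\|\bar b\cdot\nabla_tb_L\|_2\lesssim\E\cdot T^{\frac32}\eps+T^{-1}\E\cdot T^{\frac52}\eps .
\]

\medskip
\noindent\textbf{Bound on $b_*$.} By \eqref{eq:b}, $Db_*^y=\p_mE$ with zero data, where
\[
E=\overline{\tilde v^y\tilde b^m-\tilde v^m\tilde b^y}+\bar v^y(\bar b^m_=+b_L^m)-\bar v^m_=\bar b^y+(\bar v^yb_*^m-v_*^m\bar b^y).
\]
Estimating the terms in this order,
\begin{align*}
\|\p_xE\|_1\lesssim{}&\|u\|_\infty\|\p_xu\|_1+\|\p_x\bar v^y\|_1\big(\|u\|_\infty+\|\p_xb_L\|_\infty\big)+\|u\|_\infty\|\p_x\bar b^y\|_1\\
&+\|\p_xv_*\|_2\big(\|\p_xb_*\|_2+\|\p_xb_H\|_2\big)\\
\lesssim{}&\big(T^{\frac32}+T^{\frac32}+T+T\big)\E^2 .
\end{align*}
Thus $T\|b_*^y\|_X\lesssim T^{5/2}\E^2$, and by Lemma~\ref{lem:time} also $\|b_*^y\|_1\lesssim T^{5/2}\E^2$. By Lemma~\ref{lem:Q} the other component solves
\[
Db_*^m=m^xb_*^y+\tfrac12(\bar R^--\bar R^+)^m_{\neq}
\]
with zero data. This completes the proof of \eqref{est:fb}.

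\medskip
\noindent\textbf{Bound on $h$.} By \eqref{eq:h} and $Db_L=b_L^ye_1$,
\[
Dh^\pm=-n^x(\bar v^y\mp b_*^y)-(\bar J^\pm+\bar R^{\pm,n})_{\neq} .
\]
We have $|n^x|\le|\sigma|$, and \eqref{b3} gives $\|J\|_1\lesssim T^{5/2}\E\|h\|_X$ and $\|J\|_{1,0}\lesssim T^{5/2}\E\|h\|_{X,0}$. This proves both versions of \eqref{est:h}.\qed

\section{Long-Time $x$-Average Estimates}
In this section we prove Proposition~\ref{prop:zero}. All unknowns are $x$-averages and we drop their subscript. The bar is now the $z$-average, and $\alpha\p_n=\alpha'\p_z$ with $\alpha'=\alpha n^z\ne0$.

\subsection{Removing the Lift-Up Term}
Since $\bar W^y=0$, we can define $\phi=\p_z^{-1}B^y$. Then $B^z=\bar B^z-\p_y\phi$ and $B\cdot\nabla\phi=\bar B^zB^y$. Up to the forcing by $\mathcal Q_=$, the equation $DB^y=\p_z(\alpha'V^y+B^zV^y-V^zB^y)$ gives
\[
D\phi+V\cdot\nabla\phi=(\alpha'+\bar B^z)V^y+\p_y\overline{V^y\phi}.
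\]
Since $\p_z^{-1}$ is skew-adjoint, $\overline{V^y\phi}=\frac12\overline{W^{-,y}\p_z^{-1}W^{+,y}}$. The unknowns $U^\pm=W^\pm+\phi e_1/\alpha'$ are divergence-free, satisfy $|\hat U|\approx|\hat W|$, and solve
\begin{equation}\label{eq:U}
\begin{aligned}
D^\pm U^\pm+\nabla\Pi={}&-\bar U^{\mp,z}\p_zU^\pm-\tilde U^\mp\cdot\nabla U^\pm\\
&+\frac{e_1}{\alpha'}\Big(\bar B^zU^{\mp,y}+\tfrac12\p_y\overline{U^{-,y}\p_z^{-1}U^{+,y}}\Big)+\mathcal F^\pm,
\end{aligned}
\end{equation}
where $|\hat{\mathcal F}|\lesssim|\hat{\mathcal Q}_=|$ and $\bar B^z=\frac12(\bar U^{+,z}-\bar U^{-,z})$.

\subsection{The Energy Estimate}
Let
\[
\mathcal U=\|AU\|_{L^\infty L^2}+T^{-\frac32}\|\nabla AU\|_{L^2L^2},
\]
and assume $T^{5/2}\mathcal U\le1$. We test \eqref{eq:U} with $A^2U^\pm$. The forcing contributes $O(\eps_0\mathcal U)$. The cubic terms are time integrals of expressions
\begin{equation}\label{cubic}
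\int_{\xi_1+\xi_2+\xi_3=0}\mathfrak m(\xi_1,\xi_2,\xi_3)A(\xi_3)^2\,\hat U_1(\xi_1)\hat U_2(\xi_2)\hat U_3(\xi_3),\qquad|\mathfrak m|\lesssim1+\max_i|\xi_i|,
\end{equation}
where $U_i$ is a component of $U^{\iota_i}$ and $\iota_i=\pm$. We have $A(\xi+\xi')\lesssim A(\xi)+A(\xi')$ and $\|A^{-1}\|_{L^2(\R\times\Z)}\lesssim T^{1/2}$. Young's inequality therefore gives
\begin{equation}\label{alg}
\|A(|\hat a|*|\hat a'|)\|_{L^2}\lesssim T^{\frac12}\|Aa\|_{L^2}\|Aa'\|_{L^2}.
\end{equation}

\medskip
\noindent\textbf{High frequencies.} If $\max|\xi_i|>T$, two of the frequencies exceed $T/2$, so $|\mathfrak m|\lesssim T^{-1}\sum_{i\ne i'}|\xi_i||\xi_{i'}|$. By \eqref{alg} this region contributes at most
\[
CT^{-\frac12}\|AU\|_{L^\infty L^2}\|\nabla AU\|_{L^2L^2}^2\lesssim T^{\frac52}\mathcal U^3 .
\]

\medskip
\noindent\textbf{Low frequencies, resonant term.} If all $|\xi_i|\le T$, then $A=\la l\ra^s$, which commutes with multiplication by a function of $y$. The contribution of $\bar U^{\mp,z}\p_zU^\pm$ is then the integral of a $z$-derivative, and it vanishes.

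\medskip
\noindent\textbf{Low frequencies, other terms.} For the other three quadratic terms in \eqref{eq:U}, let $l_1\ne0$ be the $z$-frequency of $\tilde U^\mp$, $U^{\mp,y}$ and $U^{-,y}$, respectively. Using $l_1+l_2+l_3=0$, we find in each case that the phase $\Phi=\alpha'\sum_i\iota_il_i$ satisfies
\[
|\Phi|=2|\alpha'l_1|\ge2|\alpha'| .
\]
Moreover, at least two of the $l_i$ are nonzero. With $\dot U^\pm=(\p_t\mp\alpha'\p_z)U^\pm$ we have
\[
i\Phi\,\hat U_1\hat U_2\hat U_3=\p_t(\hat U_1\hat U_2\hat U_3)-\hat{\dot U}_1\hat U_2\hat U_3-\hat U_1\hat{\dot U}_2\hat U_3-\hat U_1\hat U_2\hat{\dot U}_3 .
\]
We insert this in \eqref{cubic} and integrate in time. As $|\mathfrak m/\Phi|\lesssim T$, the boundary terms are $O(T^{3/2}\mathcal U^3)$.

Every quadratic term in \eqref{eq:U} has a factor that is differentiated or has no $z$-average. By \eqref{alg} and Poincar\'e's inequality in $z$,
\[
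\|\one_{|\xi|\le T}A\dot U\|_{L^2}\lesssim(\mu T+T^{\frac12}\mathcal U)\|\nabla AU\|_{L^2}+\|A\mathcal F\|_{L^2}\lesssim T^{-2}\|\nabla AU\|_{L^2}+\|A\mathcal F\|_{L^2}.
\]
In each term containing $\dot U$, one of the other two factors has $l_i\ne0$, so it is also controlled by $\|\nabla AU\|_{L^2}$. These terms therefore contribute at most
\[
CT^{\frac32}\big(T^{-2}\mathcal U\|\nabla AU\|_{L^2L^2}^2+\eps_0\mathcal U^2\big)\lesssim T^{\frac52}\mathcal U^3+\eps_0\mathcal U .
\]

Altogether $\mathcal U^2\lesssim\eps_0^2+\eps_0\mathcal U+T^{5/2}\mathcal U^3$. For small $\delta_0$, continuity in $t_1$ gives $\mathcal U\lesssim\eps_0$.\qed

\section{Long-Time Enhanced Dissipation}\label{sec:late}
In this section we prove Proposition~\ref{prop:late}. The norms $\|\cdot\|_p$, $X$ and $Y$ are taken with Sobolev index $0$ throughout. In particular $\|\cdot\|_2$ is a weighted $L^2_tL^2$ norm. The hypothesis and the Cauchy--Schwarz inequality in frequency give
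\begin{equation}\label{coef}
\begin{gathered}
\|(w_=,\p_zw_=)\|_{L^\infty}\lesssim\delta_0T^{-2},\qquad\|\nabla w_=\|_{L^\infty}\lesssim\delta_0T^{-1},\\
\|\la\p_z\ra\p_yw_=\|_{L^2}\lesssim\delta_0T^{-\frac32},\qquad\|w^y_=\|_{L^\infty}\lesssim\delta_0T^{-\frac52}.
\end{gathered}
\end{equation}
The last bound uses incompressibility in the form $|\hat w^y_=|\le|l||\hat w_=|/|(\eta,l)|$.

\subsection{The $L^2$ Estimate}
We claim that
\begin{equation}\label{L2}
\|w_{\neq}\|_2\lesssim T^3\big(\|W_{\neq}(t_0)\|_{H^1}+\|\mathcal Q\|_2\big).
\end{equation}
We regard $\mathcal Q$ as a forcing. The rest of $Q^\pm_{\neq}$ is $w_=^\mp\cdot\nabla_tw_{\neq}^\pm+w_{\neq}^\mp\cdot\nabla w_=^\pm$, which does not couple different $k$. So it suffices to prove \eqref{L2} for the part $w_k$ with a fixed $k\ne0$.

If $|k|>2T^{3/2}$, then $\mu k^2>4$. The dissipation then dominates the lift-up term, $\nabla w_=$ and the weight, and \eqref{L2} is the basic energy estimate.

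Let $|k|\le2T^{3/2}$. We decompose $w_k$ as in \eqref{dec}, now with $b_L=0$:
\[
w_k^\pm=a^\pm+h^\pm n,\qquad a^\pm=u^\pm+v_*\pm b_* .
\]
Define
\[
\mathcal S=\|u\|_X+T^{-\frac12}|k|^{-1}\|f\|_X+T|k|^{-1}\|b_*^y\|_X+T^{-\frac12}\|h\|_X .
\]
Lemma~\ref{lem:time} and incompressibility give
\[
\|a\|_2\lesssim T^{\frac12}\mathcal S,\qquad\|\nabla_tu\|_2\le T^{\frac32}\mathcal S,\qquad\|h\|_2\lesssim(TT_k)^{\frac12}\mathcal S,\qquad\|\nabla_th\|_2\le T^2\mathcal S .
\]
We apply Lemma~\ref{lem:lin}, with $r=0$, to the four unknowns. The data and $\mathcal Q$ contribute at most $CT^{3/2}(\|W_k(t_0)\|_{H^1}+\|\mathcal Q_k\|_2)$ to $\mathcal S$. We show that the terms containing $w_=$ contribute $O(\delta_0\mathcal S)$.

\medskip
\noindent\textbf{Bound on $u$.} In divergence form, the terms with $a$ contribute $T^{3/2}\|w_=\|_{L^\infty}\|a\|_2\lesssim\delta_0\mathcal S$. The terms $(w_=\cdot\nabla_th)n$ and $h\p_nw_=$ contribute
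\[
T_k^{\frac12}\delta_0\big(T^{-\frac52}\|\nabla_th\|_2+T^{-2}|k|\|h\|_2\big)\lesssim\delta_0\big(1+T^{-\frac32}|k|T_k\big)\mathcal S\lesssim\delta_0\mathcal S .
\]

\medskip
\noindent\textbf{Bound on $b_*^y$.} The function $h$ does not appear in $E$. So the contribution is at most
\[
CT|k|^{-1}\cdot T^{\frac12}|k|\cdot\delta_0T^{-2}\|a\|_2\lesssim\delta_0\mathcal S .
\]

\medskip
\noindent\textbf{Bound on $f$.} Again $h$ does not appear, because $\overline{h\p_nw_=}=0$. By \eqref{eq:f} it suffices to show
\begin{equation}\label{latef}
\|\overline{w_=\cdot\nabla_ta}\|_2+\|\overline{a\cdot\nabla w_=}\|_2\lesssim\delta_0|k|T^{-1}\mathcal S .
\end{equation}
We write $\overline{w_=^z\p_za}=\p_z\overline{w_=^za}-\overline{a\p_zw_=^z}$. Then all terms with $\p_x$ or $\p_z$ are bounded by $C\delta_0|k|T^{-2}\|a\|_2$. Since $\bar w^y_==0$,
\[
\|\overline{w_=^y\p_y^ta}\|_2=\|\overline{w_=^y\p_y^tu}\|_2\lesssim\delta_0T^{-\frac52}T^{\frac32}\mathcal S .
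\]
In $\overline{a^y\p_yw_=}$, the $z$-mode $l'$ of $w_=$ meets only the mode $l=-\sigma k-l'$ of $a$. For this mode, Sobolev embedding in $y$ and incompressibility give
\[
\|a_l^y\|_{L^\infty_y}\lesssim\|a_l^y\|_{L^2_y}+\|\p_y^ta_l^y\|_{L^2_y}\lesssim|k|\la l'\ra\|a_l\|_{L^2_y}.
\]
The Cauchy--Schwarz inequality in $l'$ and \eqref{coef} give $\|\overline{a^y\p_yw_=}\|_2\lesssim\delta_0|k|T^{-3/2}\|a\|_2$. This proves \eqref{latef}.

\medskip
\noindent\textbf{Bound on $h$.} In divergence form, the terms with $w_=$ contribute $T\cdot\delta_0T^{-2}\|w_k\|_2\lesssim\delta_0\mathcal S$. By Lemma~\ref{lem:time}, the linear term in \eqref{eq:h} contributes
\[
T^{-\frac12}\big(\|v_*^y\|_1+\|b_*^y\|_1\big)\lesssim T^{-\frac12}|k|^{-1}\|f\|_X+T|k|^{-1}\|b_*^y\|_X,
\]
and both terms on the right have just been estimated.

\medskip
For small $\delta_0$ we absorb the terms $O(\delta_0\mathcal S)$. Since $\|w_k\|_2\lesssim T\mathcal S$, we obtain \eqref{L2}.

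\subsection{Higher Derivatives}
We have $\|W\|_{H^s}\lesssim T^s$. The $H^s$ energy estimate in the original frame gives
\[
\tfrac12\p_t\|W_{\neq}\|_{H^s}^2+\mu\|\nabla W_{\neq}\|_{H^s}^2\le C\|W_{\neq}\|_{H^s}^2+CT^s\|W_{\neq}\|_{H^s}\|\nabla W_{\neq}\|_{H^s}.
\]
By interpolation between $L^2$ and $H^{s+1}$, there is $j_0=j_0(s)$ such that
\[
\p_t\|W_{\neq}\|_{H^s}^2+\tfrac{2c}T\|W_{\neq}\|_{H^s}^2+\mu\|\nabla W_{\neq}\|_{H^s}^2\lesssim T^{j_0}\|W_{\neq}\|_{L^2}^2 .
\]
We multiply by $e^{2c(t-t_0)/T}$ and integrate. Estimate \eqref{L2} and $\|\mathcal Q\|_2\lesssim\mathcal M^2$ give Proposition~\ref{prop:late}.\qed

\section{Nonlinear Growth Along an Echo Chain}
In this section we prove Theorem~\ref{thm:inst}. The argument does not use the stability estimates, and it has its own notation.

\subsection{Reduction and Initial Data}
Write $\sigma=j_2/j_1$ with integers $j_1\geq1$ and $j_2$, and let $j=(j_1^2+j_2^2)^{1/2}$. Consider solutions that depend only on
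\[
x'=j_1x-j_2z,\qquad y'=jy,\qquad t'=j_1t/j .
\]
Their $(m,y)$-components, multiplied by $j^2/j_1$, solve the $2d$ MHD equations around Couette flow on $\T\times\R$, with no background field and with diffusivity $\mu j^3/j_1$. The $n$-components solve a linear parabolic system and do not act back. Such solutions are globally smooth. The constant factors are absorbed by decreasing $\kappa$, so it suffices to treat the $2d$ system.

In the moving frame write $v=(-\p_y^t\psi,\p_x\psi)$, $b=(-\p_y^tg,\p_xg)$ and $f=\Delta_t\psi$. With $\{\psi,g\}=\p_x\psi\p_yg-\p_y\psi\p_xg$, the system is
\[
Df=-\{\psi,f\}+\{g,\Delta_tg\},\qquad Dg=-\{\psi,g\}.
\]
Choose $0<\theta\le1/40$ and an even integer $M\ge4$ such that
\begin{equation}\label{theta}
\frac{1+21\theta}{5/2-2\theta}\le\frac25+\kappa,\qquad\frac3{5/2-2\theta}\le\frac65+\kappa,\qquad\theta(M-1)\ge N+2 .
\end{equation}
For a large constant $K$, define $S,L,a,\lambda,\varrho,\nu$ by
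\[
\eps=S^{2\theta-\frac52},\quad L=S^\theta,\quad a=LS^{-\frac52},\quad\lambda=KL,\quad\varrho=\lambda^{-20},\quad\nu=\mu S^3 .
\]
By \eqref{theta}, $\nu\le1$. Implicit constants may depend on $M$ and $N$, but not on $K$ or $S$. We fix $K$ first and then take $S$ large. In particular $S\ge\lambda^{32}$.

We rescale by $\tau=t/S\in[0,M]$, $Y=Sy$ and
\[
g=a\Gamma,\qquad f=a^2S^4\Omega,\qquad\psi=a^2S^3\Psi .
\]
The frequency dual to $(x,Y)$ is $\zeta=(k,H)$, and $|\zeta|=|k|+|H|$. We normalize the Fourier transform so that products become convolutions. Let $\mathcal D$ be the multiplier $-p^2$, where $p=|(k/S,H-k\tau)|$. With brackets now taken in $(x,Y)$,
\begin{equation}\label{scaled}
\begin{gathered}
(\p_\tau-\nu\mathcal D)\Omega=-L^2\{\Psi,\Omega\}+\{\Gamma,\mathcal D\Gamma\},\\
(\p_\tau-\nu\mathcal D)\Gamma=-L^2\{\Psi,\Gamma\},\qquad\Omega=S\mathcal D\Psi .
\end{gathered}
\end{equation}

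Fix an even function $0\le\chi\in C_c^\infty(-1,1)$ of integral one, and let $\chi_S(H)=S\chi(SH)$. The only nonzero modes of the data are
\[
\hat\Gamma_{in}(\pm1,H)=\chi_S(H),\qquad\hat\Omega_{in}(\pm M,H)=\varrho\lambda^{-M}\chi_S(H\mp M).
\]
Then $\|B_{in}\|_{H^N}\lesssim a$ and $\|V_{in}\|_{H^N}\lesssim aS^{N+3/2}L^{1-M}\le a$. Since $a=\eps/L$, the data have norm at most $\eps$. By the symmetry $(x,\Gamma)\mapsto(x+\pi,-\Gamma)$, the function $\Gamma$ contains only odd $k$ at all times, and $\Omega$ only even $k$.

Let $\Gamma_0,\Omega_0$ be the solutions of $(\p_\tau-\nu\mathcal D)(\Gamma_0,\Omega_0)=0$ with these data, and let $\Gamma_1=\Gamma-\Gamma_0$. Let $\mathcal I$ be the inverse of $\p_\tau-\nu\mathcal D$ with zero data, and define
\[
\mathcal A\Psi=-L^2\mathcal I\{\Psi,\Gamma_0\},\qquad
\mathcal B\Gamma_1=\mathcal I\big(\{\Gamma_0,\mathcal D\Gamma_1\}+\{\Gamma_1,\mathcal D\Gamma_0\}\big),\qquad
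\mathcal C=(S\mathcal D)^{-1}.
\]
Then \eqref{scaled} reads
\begin{equation}\label{duh}
\Gamma_1=\mathcal A\Psi+\Gamma_{nl},\qquad\Omega=\Omega_0+\mathcal B\Gamma_1+\Omega_{nl},\qquad\Psi=\mathcal C\Omega,
\end{equation}
where
\[
\Gamma_{nl}=-L^2\mathcal I\{\Psi,\Gamma_1\},\qquad\Omega_{nl}=\mathcal I\big(-L^2\{\Psi,\Omega\}+\{\Gamma_1,\mathcal D\Gamma_1\}+\{\Gamma_0,\mathcal D\Gamma_0\}\big).
\]

We argue on the Friedrichs approximations, in which the brackets are truncated to $|\zeta|\le R$. All norms below are then finite, and all bounds are uniform for large $R$. The approximate velocities converge in $C_tL^2$ on bounded intervals to the smooth solution, so the final lower bound passes to the limit.

\subsection{Weights and Operator Bounds}
An echo lowers $|k|$ by two and gains a factor $L^2$. The weight $\lambda^{|k|}$ compensates for exactly this gain, and it is submultiplicative. To recover derivatives we combine it with an analytic weight:
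\[
\mathsf w=\lambda^{|k|}e^{r(\tau)|\zeta|},\qquad r(\tau)=2M+1-\int_0^\tau\vartheta,\qquad\vartheta=2+\varrho^{-\frac12}\mathsf n,
\]
where
\[
\mathsf n(\tau)=\int\mathsf w|\zeta|\la p\ra\big(|\hat\Psi|+|\hat\Gamma_1|\big)\dd\zeta .
\]
This is an ordinary differential equation for $r$. We work on the largest interval $[0,\tau_1]\subset[0,M]$ on which $r\ge0$.

Let $q=\la p\ra$ for $k\ne0$, and $q=p=|H|$ for $k=0$. For a function $u(\tau,\zeta)$ define
\[
\|u\|_{\mathcal Y}=\iint\mathsf w|u|\dd\tau\dd\zeta,\qquad\|u\|_{\mathcal X}=\int\sup_\tau\mathsf w|u|\dd\zeta+\|\vartheta|\zeta|u\|_{\mathcal Y},
\]
and set
\[
\|\Omega\|_{\mathcal O}=\|\hat\Omega/q\|_{\mathcal X},\qquad\|\Gamma\|_{\mathcal G}=\|\la p\ra\hat\Gamma\|_{\mathcal X},\qquad\|\Psi\|_{\mathcal P}=\||\zeta|\la p\ra\hat\Psi\|_{\mathcal Y}.
\]
We have $|\p_\tau\log\la p\ra|\le|k|\le\frac12\vartheta|\zeta|$. So both $\mathsf w/q$ and $\mathsf w\la p\ra$ decay at least at the rate $\frac12\vartheta|\zeta|$. Duhamel's formula gives
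\begin{equation}\label{I}
\|\mathcal IG\|_{\mathcal O}\le3\|\hat G/q\|_{\mathcal Y},\qquad\|\mathcal IG\|_{\mathcal G}\le3\|\la p\ra\hat G\|_{\mathcal Y},\qquad\|\Omega_0\|_{\mathcal O}\lesssim\varrho .
\end{equation}
The resonant set is
\[
\mathcal R=\big\{(\tau,k,H):\ 0<|k|\le\lambda^{10},\ |\tau-H/k|\le S^{-\frac12}\big\}.
\]

\begin{lemma}\label{lem:ops}
The linear operators satisfy
\begin{gather*}
\|\mathcal A\|_{\mathcal P\to\mathcal G}\lesssim L^2\lambda,\qquad\|\mathcal B\|_{\mathcal G\to\mathcal O}\lesssim\lambda,\\
\|\mathcal C\|_{\mathcal O\to\mathcal P}\lesssim1,\qquad\|\one_{\mathcal R^c}\mathcal C\|_{\mathcal O\to\mathcal P}\lesssim\lambda^{-10},
\end{gather*}
also when their kernels are replaced by their absolute values. For the parts of $\mathcal A$ and $\mathcal B$ that lower $|k|$, the factor $\lambda$ improves to $\lambda^{-1}$. Moreover, with $\mathcal N=\|\Omega\|_{\mathcal O}+\|\Gamma_1\|_{\mathcal G}$,
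\begin{equation}\label{nl}
\|\Gamma_{nl}\|_{\mathcal G}+\|\Omega_{nl}\|_{\mathcal O}\lesssim\lambda^{-8}\mathcal N+\lambda^2S^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
Write $\zeta=\zeta'+\zeta''$. The bracket has symbol $-\zeta'\wedge\zeta''=H'k''-k'H''$. We have
\[
|\zeta'\wedge\zeta''|\le|\zeta'||\zeta''|,\qquad\la p\ra\lesssim\la p'\ra\la p''\ra,\qquad|p'^2-p''^2|\le p(p'+p'')\le q(p'+p'').
\]
The function $\hat\Gamma_0$ has bounded $L^1$ norm and is supported where $|k''|=1$ and $|H''|\le1/S$. There $p''\lesssim1$ and $\mathsf w(\zeta)\lesssim\lambda^{|k|-|k'|}\mathsf w(\zeta')$. The symbol in $\mathcal B$ is $(\zeta'\wedge\zeta'')(p''^2-p'^2)$. So the bounds on $\mathcal A$ and $\mathcal B$ follow from \eqref{I}.

For $\mathcal C$ we must bound the multiplier $|\zeta|\la p\ra q/(Sp^2)$ from $\mathcal X$ to $\mathcal Y$. If $k=0$ or $p\ge1$, it is $O(\la\zeta\ra/S)$, which gives an operator norm $O(1/S)$. Otherwise $|\zeta|\lesssim|k|$, and it is bounded by a multiple of
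\begin{equation}\label{kernel}
\frac{|k|}{Sp^2}=\frac1{|k|}\,\frac S{1+S^2(\tau-H/k)^2}.
\end{equation}
The time integral of \eqref{kernel} is at most $\pi/|k|$. Its integral over $|\tau-H/k|>S^{-1/2}$ is at most $2S^{-1/2}$. This proves both bounds on $\mathcal C$.

We turn to \eqref{nl}. In $\{\Psi,\Omega\}$ we use
\[
|\zeta'\wedge\zeta''|\,q''/q\lesssim|\zeta'|\la p'\ra|\zeta''| .
\]
For $k\ne0$ this follows from $\la p''\ra\lesssim\la p\ra\la p'\ra$. For $k=0$ we have $|\zeta'\wedge\zeta''|=|k'|q$, and $q''\lesssim|\zeta''|$ if $k'\ne0$. In $\{\Gamma_i,\mathcal D\Gamma_i\}$ we symmetrize the symbol, which produces the factor $p''^2-p'^2$. Hence the three terms without $\Gamma_0$ contribute at most
\[
CL^2\int\mathsf n(\tau)\int\mathsf w|\zeta|\big(|\hat\Omega|/q+\la p\ra|\hat\Gamma_1|\big)\dd\zeta\dd\tau\lesssim L^2\varrho^{\frac12}\mathcal N\le\lambda^{-8}\mathcal N,
\]
because $\mathsf n\le\varrho^{1/2}\vartheta$. In $\{\Gamma_0,\mathcal D\Gamma_0\}$ we have $|\zeta'\wedge\zeta''|\le2/S$, which gives $O(\lambda^2/S)$.
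\end{proof}

On even modes we split $\one_{\mathcal R}\mathcal{CBA}\one_{\mathcal R}=\mathcal K+\mathcal K'$, where $\mathcal K$ is the part that lowers $|k|$ by two.

\begin{lemma}\label{lem:K}
We have $\|\mathcal K\|_{\mathcal P\to\mathcal P}\lesssim K^{-2}$ and $\|\mathcal K'\|_{\mathcal P\to\mathcal P}\lesssim\lambda^{-2}$.
\end{lemma}
\begin{proof}
In $\mathcal K$ both $\mathcal A$ and $\mathcal B$ lower $|k|$. Lemma~\ref{lem:ops} gives the bound $CL^2\lambda^{-2}=CK^{-2}$.

The operator $\mathcal K'$ connects $(\tau',k',H')\in\mathcal R$ to $(\tau,k,H)\in\mathcal R$ through an intermediate time $\tau''\in[\tau',\tau]$. Here $k$ and $k'$ have the same sign, $|k'|\le|k|$, and $|H-H'|\le2/S$. If $H/k\ge0$, then $H'/k'\ge H/k-1/S$. If $H/k<0$, then $\tau'\geq0>H/k$. In both cases
\[
H/k-2S^{-\frac12}\le\tau'\le\tau''\le\tau\le H/k+S^{-\frac12}.
\]
So the time integral in $\mathcal B$ runs over an interval of length at most $3S^{-1/2}$, and the frequencies involved are $O(\lambda^{10})$. We bound its integrand using the supremum part of the $\mathcal G$ norm, and then apply \eqref{kernel}. This gives
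\[
\|\mathcal K'\|_{\mathcal P\to\mathcal P}\lesssim L^2\lambda\cdot\lambda\cdot\lambda^{10}S^{-\frac12}\le\lambda^{-2}.\qedhere
\]
\end{proof}

We now fix $K$ so that $\|\mathcal K\|_{\mathcal P\to\mathcal P}\le1/2$.

\begin{prop}\label{prop:chain}
Let $\Psi_0=\one_{\mathcal R}\mathcal C\Omega_0$ and $\Psi_i=\mathcal K^i\Psi_0$. For large $S$ we have $\tau_1=M$ and
\[
\Big\|\one_{\mathcal R}\Psi-\sum_{i\ge0}\Psi_i\Big\|_{\mathcal P}\lesssim\lambda^{-2}\varrho .
\]
\end{prop}
\begin{proof}
Let $Z=\|\one_{\mathcal R}\Psi\|_{\mathcal P}$. By \eqref{duh}, Lemma~\ref{lem:ops} and $\lambda^3/S\le\lambda^{-2}\varrho$,
\[
\|\one_{\mathcal R^c}\Psi\|_{\mathcal P}\lesssim\lambda^{-10}\mathcal N,\qquad\mathcal N\lesssim\varrho+\lambda^4Z+\lambda^{-6}\mathcal N .
\]
Hence $\mathcal N\lesssim\varrho+\lambda^4Z$. Again by \eqref{duh},
\[
(1-\mathcal K)\one_{\mathcal R}\Psi-\Psi_0=\mathcal K'\one_{\mathcal R}\Psi+\one_{\mathcal R}\mathcal C\big(\mathcal{BA}\one_{\mathcal R^c}\Psi+\mathcal B\Gamma_{nl}+\Omega_{nl}\big).
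\]
The right side has $\mathcal P$ norm at most
\[
C\big(\lambda^{-2}Z+\lambda^{-6}\mathcal N+\lambda^{-2}\varrho\big)\lesssim\lambda^{-2}(\varrho+Z).
\]
Inverting $1-\mathcal K$ gives first $Z\lesssim\varrho$, and then the claimed estimate on $[0,\tau_1]$. Finally,
\[
\varrho^{-\frac12}\int_0^{\tau_1}\mathsf n\dd\tau\lesssim\varrho^{-\frac12}\mathcal N\lesssim\lambda^4\varrho^{\frac12}=\lambda^{-6}.
\]
Thus $r\ge1/2$ on $[0,\tau_1]$, which forces $\tau_1=M$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inst}}
It remains to bound the chain from below. We consider only positive $k$. There $\hat\Psi_i$ is supported on
\[
k=M-2i,\qquad|H-M|\le(2i+1)/S,\qquad|\tau-M/k|\le2S^{-\frac12}.
\]
Let $I_i$ be the integral of $|\hat\Psi_i|$ over this set. We have $\hat\Psi_0\le0$, and \eqref{kernel} gives $I_0\gtrsim\varrho\lambda^{-M}$.

Let $k=M-2i-2\ge2$. In $\mathcal K\Psi_i$ both factors $\hat\Gamma_0$ have $x$-frequency $-1$, so both wedge products equal $M+O(1/S)$. At the intermediate time $\tau''$, the difference of squares in $\mathcal B$ equals
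\[
\tau''^2-(M-(k+1)\tau'')^2+O(S^{-1})=(M-k\tau'')\big((k+2)\tau''-M\big)+O(S^{-1}).
\]
Therefore
\begin{equation}\label{rec}
\hat\Psi_{i+1}(\tau,k,H)=-\frac{L^2\one_{\mathcal R}}{Sp^2}\iiint\Xi\,\chi_S(h_1)\chi_S(h_2)\,\hat\Psi_i(\tau',k+2,H-h_1-h_2)\dd h_1\dd h_2\dd\tau',
\end{equation}
where
\[
\Xi=\int_{\tau'}^\tau\Big(M^2(M-k\tau'')\big((k+2)\tau''-M\big)+O(S^{-1})\Big)\mathsf e\dd\tau'' .
\]
Here $\mathsf e$ is a product of four heat factors, and $1\lesssim\mathsf e\le1$ because $\nu\le1$. The polynomial is positive between $M/(k+2)$ and $M/k$. The limits $\tau'$ and $\tau$ lie within $2S^{-1/2}$ of these two points. Hence $\Xi\gtrsim1$ for large $S$, and by induction each $\hat\Psi_i$ has constant sign.

The box
\[
\mathcal V_k=\{|\tau-M/k|\le1/S,\ |H-M|\le M/S\}
\]
lies in $\mathcal R$, and on it $1/(Sp^2)\gtrsim S$. Integrating \eqref{rec} gives
\[
I_{i+1}\ge\iint_{\mathcal V_k}|\hat\Psi_{i+1}(\tau,k,H)|\dd\tau\dd H\gtrsim L^2I_i .
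\]
After $M/2-1$ steps we reach $k=2$, with
\[
\iint_{\mathcal V_2}|\hat\Psi_{M/2-1}(\tau,2,H)|\dd\tau\dd H\gtrsim L^{M-2}\varrho\lambda^{-M}=K^{2-M}\lambda^{-2}\varrho .
\]
No other $\Psi_i$ contains the mode $k=2$. On this mode $\mathsf w\ge\lambda^2$, so by Proposition~\ref{prop:chain} the error has integral $O(\lambda^{-4}\varrho)$. Since $K$ is fixed and $\lambda\to\infty$, the same lower bound holds for $\hat\Psi$ itself.

From now on constants may depend on $K$. There is a time $\tau_*$ with $|\tau_*-M/2|\le1/S$ and
\[
\int_{|H-M|\le M/S}|\hat\Psi(\tau_*,2,H)|\dd H\gtrsim SL^{-2}\varrho .
\]
In the variable $\eta=SH$ this interval has length $2M$. We apply the Cauchy--Schwarz inequality and Plancherel's theorem to $v^y=a^2S^3\p_x\Psi$. At $t_*=S\tau_*$ this gives
\[
\|V^y(t_*)\|_{L^2}\gtrsim a^2S^4L^{-2}\varrho=\varrho S^{-1}\gtrsim S^{-1-20\theta}.
\]
For large $S$, \eqref{theta} now yields
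\[
\|V^y(t_*)\|_{L^2}\ge S^{-1-21\theta}\ge\eps^{\frac25+\kappa},\qquad t_*\le MS\le\eps^{-\frac25-\kappa}.
\]
This proves Theorem~\ref{thm:inst}.\qed

\end{document}
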